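\documentclass[oneside,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Rec}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Hm}{\dot H^{-1}}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}[definition]{Assumption}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}

\begin{document}

\title[Conservation laws with Kraichnan noise]
{Nonlinear conservation laws with Kraichnan noise: well-posedness and convergent discontinuous Galerkin methods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 60H15, 35L65; Secondary: 65M60, 65M15, 76F25}
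\keywords{Stochastic conservation laws, gradient noise, Kraichnan model, anomalous dissipation, discontinuous Galerkin methods, error estimates}

\begin{abstract}
We study inviscid scalar conservation laws whose nonlinear flux is driven by an incompressible Kraichnan velocity, which is white in time and only H\"older continuous in space. The theories of entropy and kinetic solutions need differentiable noise coefficients, and the theory of Le Jan and Raimond needs a linear flux. We prove existence and uniqueness for every Lipschitz flux, every roughness exponent, every dimension $d\ge2$ and all $L^2$ data, on the whole space and on large tori. On the whole space, the result holds for every isotropic incompressible noise of finite energy. The solution is the strong limit of vanishing viscosity, and the noise regularizes it. We then construct discontinuous Galerkin methods of any degree $k\ge 1$, without limiters or penalty terms, that converge with order $k/(k+2)$ in $\dot H^{-1}$, and we derive strong error estimates from this. A spectral version attains the optimal orders.
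\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Gradient noise describes how the unresolved scales of a flow move a conserved quantity \cite{FL}. In turbulence these scales are not smooth. The standard model, due to Kraichnan \cite{Kr}, is a Gaussian velocity that is white in time, incompressible, isotropic, and H\"older continuous in space with any exponent below some $\alpha\in(0,1)$. If the quantity moves at a speed that depends on its own value, as the saturation does in two-phase flow, one arrives at the stochastic partial differential equation (SPDE)
\begin{equation}\label{eq:strat}
 \partial_t u+\sum_{\ell\in L}\Div\bigl(\sigma_\ell(x)g(u)\bigr)\circ\partial_tW^\ell=0,\qquad u(0)=u_0 .
\end{equation}
Here $x\in D$, where $D$ is $\R^d$ or a torus and $d\ge2$. The $W^\ell$ are independent Wiener processes, the $\sigma_\ell$ are the divergence-free modes of the velocity, and $g$ is a nonlinear, possibly nonconvex, flux. We normalize the noise by $\sum_\ell\sigma_\ell(x)\otimes\sigma_\ell(x)=I$. The It\^o form of \eqref{eq:strat} is then
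\begin{equation}\label{eq:ito}
 du+\sum_{\ell\in L}\Div\bigl(\sigma_\ell g(u)\bigr)\,dW^\ell=\frac12\Delta A(u)\,dt,
\end{equation}
with $A'=(g')^2$. We allow $A'\ge(g')^2$ throughout, which includes an additional degenerate diffusion.

For smooth $\sigma_\ell$, equations of this kind are well posed in classes of entropy or kinetic solutions. See \cite{LPS,GS,DGHT} for the hyperbolic case and \cite{DG,FG} for equations with diffusion. All of these works assume that the noise is differentiable in space. The assumption cannot be removed by refining the usual argument: doubling the variables at distance $r$ produces an error with coefficient $r^{2\alpha-2}$, which reflects the fact that trajectories in a Kraichnan flow split.

For rough $\sigma_\ell$, the linear case $g(u)=u$ was solved by Le Jan and Raimond \cite{LR} through Wiener chaos expansions, a method tied to linearity. Linear solutions dissipate energy without viscosity and gain $1-\alpha$ derivatives \cite{CM,GGM,DGP,Ro}. Some of these effects extend to active scalars \cite{CM,GLP,LT}, but there the rough noise still acts linearly on the unknown. For a Stefan problem with nonlinear transport noise, existence is proved in \cite{CFG}. We know of no uniqueness theorem for \eqref{eq:strat} with a nonlinear flux and Kraichnan noise.

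The numerical theory has a corresponding gap. Convergent schemes are known for linear equations with regular noise \cite{FKP} and for spatially constant noise \cite{HKRS}. Recently, Christiansen and Karlsen \cite{CK} constructed local discontinuous Galerkin (LDG) methods for equations that include \eqref{eq:strat}. They proved energy stability for nonlinear fluxes and for fields that are merely square integrable with normal traces, and they computed solutions of a Kraichnan-like model (see also the simulations in \cite{LCT}). Their estimates thus reach a regime in which it was not known whether the SPDE determines a solution, or whether a scheme can converge to it.

\medskip

In this paper we answer both questions for Kraichnan noise. First, we prove that \eqref{eq:ito} has a unique solution for every Lipschitz flux, every $\alpha\in(0,1)$ and every $u_0\in L^2$ (Theorem \ref{thm:wellposed}). This holds on $\R^d$ and on every torus that is large compared with the correlation length of the noise. On $\R^d$ it holds for any isotropic incompressible noise of finite energy. The solution is the strong vanishing viscosity limit and satisfies all entropy inequalities. Moreover, $g(u)$ gains $1-\alpha$ derivatives in $L^2$, and for Burgers' flux $u$ also gains half a derivative in $L^4$ (Theorem \ref{thm:reg}).

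Second, we construct discontinuous Galerkin (DG) methods of degree $k\ge1$ on simplicial meshes for which
\begin{equation}\label{eq:intro-rate}
 \sup_{t\le T}\Bigl(\E\|u_h(t)-u(t)\|_{\Hm}^2\Bigr)^{1/2}\le Ch^{\frac{k}{k+2}}\|u_0\|_{L^2}
\end{equation}
(Theorem \ref{thm:error}). No convexity, limiter or regularity of the data is needed. If $A'$ is bounded away from zero, the $L^2$ error has order $\frac k{k+2}-\alpha$. If $g$ is not affine on any interval and $u_0$ is bounded, then $u_h\to u$ in measure, with a rate, for every $k$. For a spectral version of the method the orders in $\Hm$ and $L^2$ are $1$ and $1-\alpha$, and neither can be improved in general.

The proofs rest on the quantity
\begin{equation}\label{eq:Gamma}
 \Gamma(a,b):=(a-b)\bigl(A(a)-A(b)\bigr)-\bigl(g(a)-g(b)\bigr)^2
 \ge\frac12\int_b^a\!\!\int_b^a\bigl(g'(s)-g'(s')\bigr)^2\,ds\,ds',
\end{equation}
which is familiar from Tartar's compensated compactness argument \cite{Ta}. When the difference of two solutions is measured in $\Hm$, the It\^o correction yields the first product in \eqref{eq:Gamma}. The quadratic variation is a nonlocal expression, and we show that it is at most the second product, with constant exactly one. The reason is that incompressibility turns averages over spheres in $\R^d$ into averages over spheres in $\R^{d+2}$, where $|\zeta|^{-2}$ is superharmonic. The same holds for a whole family of kernels, one for each length scale. This family gives the regularity, and it supports a doubling of variables in $\Hm$ that replaces Kuznetsov's argument \cite{Ku} in the error analysis.

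Several ingredients come from earlier work. The decay of the $\Hm$ norm under \emph{linear} Kraichnan noise was exploited by Coghi and Maurelli \cite{CM} and studied further in \cite{GGM}. Monotonicity in $H^{-1}$ is classical for porous media equations \cite{LiuR}. It is used for conservative noise dominated by diffusion in \cite{DKP}, and for numerical schemes in \cite{BGV}. A related cancellation with spatially constant noise occurs for the stochastic curve shortening flow \cite{ER}. Our schemes combine the LDG structure \cite{CS,CK} with a conforming recovery operator, as in \cite{GP,VZ}.

\medskip

Section \ref{sec:prelim} describes the noise and fixes notation. Section \ref{sec:noise} estimates the quadratic variation. Section \ref{sec:spde} proves well-posedness and regularity for the SPDE. Section \ref{sec:dg} introduces the schemes, proves the error estimates, and discusses their sharpness and limitations. Appendix \ref{sec:app} treats the noise on the torus.

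\section{Preliminaries}\label{sec:prelim}

We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(D)$, and $X_\ell f:=\Div(\sigma_\ell f)$. Constants $C,c>0$ do not depend on $u_0$, $h$, $r$, or the noise cutoff $N$.

\subsection{Stochastic background}
Let $D=\R^d$ or $D=(\R/\Lambda\mathbb Z)^d$, with frequency space $\widehat D=\R^d$ or $\frac{2\pi}\Lambda\mathbb Z^d$. For $\eta\ne0$ let $P_\eta$ be the orthogonal projection onto $\eta^\perp$. The countably many fields $\sigma_\ell$ are bounded and divergence-free, and they satisfy
\begin{equation}\label{eq:cov}
 \sum_{\ell\in L}\sigma_\ell(x)\otimes\sigma_\ell(y)=\frac d{d-1}\int e^{i\eta\cdot(x-y)}P_\eta\,\nu(d\eta)
\end{equation}
for a probability measure $\nu$ on $\widehat D\setminus\{0\}$. For $\alpha\in(0,1)$ put $q(\eta):=(1+|\eta|^2)^{-d/2-\alpha}$.

\begin{assumption}\label{ass:noise}
One of the following holds.
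\begin{enumerate}
\item[(a)] $D=\R^d$ and $\nu$ is invariant under rotations.
\item[(b)] $D$ is a torus, the mass of $\nu$ at each $\eta\in\widehat D\setminus\{0\}$ is proportional to $q(\eta)$, and $\Lambda\ge\Lambda_0(d,\alpha)$, with $\Lambda_0$ from Lemma \ref{lem:mu}.
\end{enumerate}
We speak of \emph{Kraichnan noise} in case (b), and in case (a) when $\nu$ is proportional to $q(\eta)\,d\eta$.
\end{assumption}

By symmetry, \eqref{eq:cov} equals $I$ at $x=y$. We expand the noise separately on each shell $n-1<|\eta|\le n$. For $N\in\mathbb N\cup\{\infty\}$ there is then a set $L_N\subset L$ of modes that carries exactly the part $|\eta|\le N$ of \eqref{eq:cov}. On the torus the modes are sines and cosines, and $L_N$ is finite for finite $N$.

\begin{assumption}\label{ass:flux}
The functions $g,A:\R\to\R$ are Lipschitz, $g(0)=A(0)=0$, and $A'\ge(g')^2$ almost everywhere. The initial datum $u_0\in L^2(D)$ is deterministic.
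\end{assumption}

Both assumptions are in force from now on. We fix a stochastic basis carrying the $W^\ell$.

\begin{definition}
A \emph{weak solution} of \eqref{eq:ito} is an adapted process $u$ with continuous paths in $H^{-2}(D)$, belonging to $L^2(\Omega\times(0,T)\times D)$ for every $T$, such that for all $\varphi\in H^2(D)$ and $t\ge0$, almost surely,
\[
 (u(t),\varphi)=(u_0,\varphi)+\frac12\int_0^t(A(u),\Delta\varphi)\,ds+\sum_{\ell\in L}\int_0^t(\sigma_\ell g(u),\nabla\varphi)\,dW^\ell .
\]
\end{definition}

We use the following special case of the Krylov--Rozovskii theorem \cite[Thm.~4.2.4]{LiuR}.

\begin{theorem}[Monotone SPDEs]\label{thm:KR}
Let $V\subset H\subset V^*$ be a Gelfand triple of separable Hilbert spaces. Let $\mathcal A:V\to V^*$ and $\mathcal B:V\to\ell^2(H)$ be Lipschitz maps vanishing at zero, such that
\[
 2\langle\mathcal Av-\mathcal A\tilde v,v-\tilde v\rangle+\|\mathcal Bv-\mathcal B\tilde v\|_{\ell^2(H)}^2\le-c\|v-\tilde v\|_V^2+C\|v-\tilde v\|_H^2 .
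\]
For each $v(0)\in H$, the equation $dv=\mathcal Av\,dt+\sum_\ell\mathcal B_\ell v\,dW^\ell$ has a unique adapted solution that has continuous paths in $H$ and belongs to $L^2(\Omega\times(0,T);V)$ for every $T$.
\end{theorem}

\subsection{Fourier notation}
For an even real function $m$, set
\[
 \langle f_1,f_2\rangle_m:=\int_{\widehat D}m\,\hat f_1\overline{\hat f_2}\,d\zeta,\qquad\|f\|_m^2:=\langle f,f\rangle_m,
\]
where $d\zeta$ is the Plancherel measure. The choice $m=|\zeta|^{-2}$ gives the norm of $\Hm$. On the torus this norm is finite only for functions of mean zero.

We need a special mollifier. Take a smooth, radially nonincreasing $\beta\ge0$ on $\R^{d+2}$, supported in the ball of radius $\frac12$. Then $\beta*\beta$ is also radially nonincreasing. Denote its profile by $\theta$, and scale $\beta$ so that $\int_0^1s\theta(s)\,ds=1$. For $r>0$ define
\[
 \hat\rho_r(\zeta):=\int_{r|\zeta|}^\infty s\theta(s)\,ds .
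\]
An integration by parts in the Hankel transform (the dimension walk of \cite[Ch.~9]{We}) shows that the $d$-dimensional Fourier transform of $\hat\rho_1$ has the same profile as the $(d+2)$-dimensional transform of $\beta*\beta$. It is therefore nonnegative. Hence $\hat\rho_r$ is the multiplier of convolution with an even probability density $\rho_r$ on $D$, and it vanishes for $|\zeta|\ge1/r$. Put
\begin{equation}\label{eq:phi}
 \psi_r:=1-\hat\rho_r,\qquad\phi_r(\zeta):=\frac{\psi_r(\zeta)}{|\zeta|^2}=\frac{r^2}2\int_0^1\theta\bigl(r|\zeta|\sqrt s\bigr)\,ds,
\end{equation}
and $\psi_\infty:=1$, $\phi_\infty:=|\zeta|^{-2}$. For finite $r$, the function $\phi_r$ is smooth, radially nonincreasing, and equal to $|\zeta|^{-2}$ for $|\zeta|\ge1/r$. Consequently, for $j\le2$,
\begin{equation}\label{eq:phibounds}
 \min(1,r^2|\zeta|^2)\le\psi_r\le1,\qquad|\nabla^j\phi_r|\le C\max(|\zeta|,1/r)^{-2-j}.
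\end{equation}
We also record that
\begin{equation}\label{eq:incr}
 \langle f_1,f_2\rangle_{\psi_r}=\frac12\iint\rho_r(x-y)\bigl(f_1(x)-f_1(y)\bigr)\bigl(f_2(x)-f_2(y)\bigr)\,dx\,dy,
\end{equation}
and we abbreviate
\[
 \Gamma_r(v,\tilde v):=\iint\rho_r(x-y)\,\Gamma\bigl(v(x),\tilde v(y)\bigr)\,dx\,dy\ge0 .
\]

\subsection{Finite element notation}
Let $\mathcal T_h$ be a conforming, shape-regular, quasi-uniform simplicial mesh of $D$ of size $h\le1$. For $k\ge1$, let $\V\subset L^2(D)$ consist of the piecewise polynomials of degree at most $k$. Let $\Pi$ be the $L^2$ projection onto $\V$, and set $\V_c:=\V\cap H^1(D)$. Standard interpolation and inverse estimates \cite{BS} give
\begin{gather}
 \inf_{\chi\in\V_c}\bigl(\|v-\chi\|+h\|\nabla(v-\chi)\|\bigr)\le Ch^j\|\nabla^jv\|,\qquad1\le j\le k+1,\label{eq:approx}\\
 \|\varphi(\cdot+\tau)-\varphi\|^2\le C|\tau|h^{-1}\|\varphi\|^2,\qquad\varphi\in\V,\ |\tau|\le h.\label{eq:shift}
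\end{gather}

We define a local \emph{recovery operator} $\Rec:\V\to H^1(D)$ as follows. Let $\bar\varphi\in\V_c$ be obtained by averaging the values of $\varphi$ at each Lagrange node. Let $b_K$ be the product of the barycentric coordinates of $K\in\mathcal T_h$. On $K$, set $\Rec\varphi:=\bar\varphi+b_K\pi_K$, where $\pi_K$ is the unique polynomial of degree at most $k$ for which $\Rec\varphi-\varphi$ is orthogonal on $K$ to all such polynomials. By construction and scaling,
\begin{equation}\label{eq:rec}
 \Pi\Rec\varphi=\varphi,\qquad\|\Rec\varphi\|+h\|\nabla\Rec\varphi\|\le C\|\varphi\|,\qquad\Rec\varphi=\varphi\ \text{ if }\varphi\in\V_c .
\end{equation}
Thus $\Y:=\Rec\V$ is a closed subspace of $H^1(D)$ that contains $\V_c$.

We also consider the \emph{spectral case}. There $\V=\V_c=\Y$ consists of the $L^2$ functions with spectrum in $\{|\zeta|\le1/h\}$, and $\Rec$ is the identity. Properties \eqref{eq:approx}--\eqref{eq:rec} then hold for every $k$.

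\section{The quadratic variation of the noise}\label{sec:noise}

For a bounded even function $m$, define
\[
 \M m(\zeta):=\frac d{d-1}\int\frac{|P_\eta\zeta|^2}{|\zeta+\eta|^2}\,m(\zeta+\eta)\,\nu(d\eta),
\]
where the integrand is zero if $\zeta+\eta=0$. Since $P_\eta\zeta=P_\eta(\zeta+\eta)$, the quotient is at most one.

\begin{lemma}\label{lem:transfer}
For $f_1,f_2\in L^2(D)$,
\[
 \sum_{\ell\in L}\langle X_\ell f_1,X_\ell f_2\rangle_{m/|\zeta|^2}=\langle f_1,f_2\rangle_{\M m}.
\]
The same holds for the sum over $L\setminus L_N$ if $\nu$ is restricted to $\{|\eta|>N\}$.
\end{lemma}

\begin{proof}
Since $\sum_\ell\|\sigma_\ell f\|^2=d\|f\|^2$, both sides are continuous on $L^2\times L^2$. We may therefore take $f_1,f_2\in L^1\cap L^2$. By \eqref{eq:cov},
\[
 \sum_\ell\widehat{\sigma_\ell f_1}(\zeta)\otimes\overline{\widehat{\sigma_\ell f_2}(\zeta)}=\frac d{d-1}\int\hat f_1(\zeta-\eta)\overline{\hat f_2(\zeta-\eta)}\,P_\eta\,\nu(d\eta).
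\]
Contract with $m(\zeta)|\zeta|^{-2}\zeta\otimes\zeta$, integrate in $\zeta$, and replace $\zeta$ by $\zeta+\eta$.
\end{proof}

The following symbols measure the difference between the It\^o correction and the quadratic variation:
\[
 \mu_r:=\psi_r-\M\psi_r,\qquad\mu:=\mu_\infty=1-\M1 .
\]

\begin{lemma}\label{lem:mu}
Let $r\in(0,1]\cup\{\infty\}$.
\begin{enumerate}
\item[(i)] In case (a) of Assumption \ref{ass:noise}, $\mu_r\ge0$.
\item[(ii)] There is $\Lambda_0(d,\alpha)$ such that for Kraichnan noise, on $\R^d$ or on a torus with $\Lambda\ge\Lambda_0$,
\begin{equation}\label{eq:mu}
 c\,w_r\le\mu_r\le C\,w_r,\qquad w_r(\zeta):=\psi_r(\zeta)\max(1,|\zeta|,1/r)^{-2\alpha}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Consider case (a) and fix $\zeta\ne0$. Let $\eta$ be uniformly distributed on a sphere of radius $s$ in $\R^d$. The angle $\vartheta$ between $\eta$ and $\zeta$ has density proportional to $\sin^{d-2}\vartheta$. The weight $\frac d{d-1}|P_\eta\zeta|^2/|\zeta|^2=\frac d{d-1}\sin^2\vartheta$ has mean one. It changes this density into the one proportional to $\sin^d\vartheta$, which is the law of the polar angle on a sphere in $\R^{d+2}$. Regard the radial function $\phi_r$ as a function on $\R^{d+2}$, and let $S_s\phi_r(\zeta)$ be its mean over the sphere of radius $s$ centered at $(\zeta,0,0)$. We have shown that
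\begin{equation}\label{eq:lift}
 \mu_r(\zeta)=|\zeta|^2\int\bigl(\phi_r(\zeta)-S_{|\eta|}\phi_r(\zeta)\bigr)\,\nu(d\eta).
\end{equation}

Since $d+2\ge4$, the function $|\zeta|^{-2}$ is superharmonic on $\R^{d+2}$. So is $\min(1,a^2|\zeta|^{-2})$ for every $a>0$. Because $\theta$ is nonincreasing, it is a positive superposition of indicators of intervals $[0,a]$. By \eqref{eq:phi}, $\phi_r$ is then a positive superposition of these superharmonic functions. Hence the integrand in \eqref{eq:lift} is nonnegative, and (i) follows.

Next, let $R=\max(1,|\zeta|,1/r)$. Then $\phi_r(\zeta)\ge R^{-2}$, while $S_s\phi_r(\zeta)\le(2R)^{-2}$ for $s\ge3R$. Therefore $\mu_r(\zeta)\ge\frac34\psi_r(\zeta)\,\nu(|\eta|\ge3R)$. This is the lower bound in \eqref{eq:mu} on $\R^d$. The upper bound, and both bounds on the torus, are proved in Appendix \ref{sec:app}.
\end{proof}

In particular, $\mu\ge0$ and $\mu_r\ge0$ under Assumption \ref{ass:noise}. For Kraichnan noise, $\|\cdot\|_\mu$ is equivalent to the $H^{-\alpha}$ norm, and $\mu_r\le C\mu$.

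\section{Well-posedness and regularity}\label{sec:spde}

\subsection{Stability estimates}
All estimates in this subsection come from one balance law.

\begin{lemma}\label{lem:balance}
Let $u$ and $\tilde u$ be weak solutions for the pairs $(g,A)$ and $(g,\tilde A)$, and set $w=u-\tilde u$. Let $m$ be one of $1$, $\psi_r$, $1-\hat\rho_r^2$, and assume that $\|w(0)\|_{m/|\zeta|^2}<\infty$. Then, for all $t\ge0$,
\[
 \E\|w(t)\|_{m/|\zeta|^2}^2=\|w(0)\|_{m/|\zeta|^2}^2+\E\int_0^t\Bigl(\|g(u)-g(\tilde u)\|_{\M m}^2-\langle A(u)-\tilde A(\tilde u),w\rangle_m\Bigr)\,ds .
\]
\end{lemma}

\begin{proof}
Replace $m$ by $m1_{\{1/n\le|\zeta|\le n\}}$. The quadratic form on the left is then bounded on $H^{-2}$, where $w$ is an It\^o process with square-integrable coefficients. It\^o's formula and Lemma \ref{lem:transfer} give the identity for the truncated weight. Let $n\to\infty$, using dominated convergence in the last term and monotone convergence in the others. On the torus the mean of $w$ is conserved, and either this mean or $m(0)$ vanishes. The zero mode therefore does not affect the identity.
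\end{proof}

Taking $m=1$ and $\tilde A=A$ gives the following result.

\begin{theorem}[Contraction in $\Hm$]\label{thm:contraction}
If $u$ and $\tilde u$ are weak solutions of \eqref{eq:ito} with $u_0-\tilde u_0\in\Hm$, then
\[
 \E\|u(t)-\tilde u(t)\|_{\Hm}^2+\E\int_0^t\Bigl(\int_D\Gamma(u,\tilde u)\,dx+\|g(u)-g(\tilde u)\|_\mu^2\Bigr)\,ds=\|u_0-\tilde u_0\|_{\Hm}^2 .
\]
Both terms under the time integral are nonnegative. In particular, weak solutions are unique.
\end{theorem}

The weights $\psi_r$ give information on each length scale.

\begin{theorem}[Regularization by the noise]\label{thm:reg}
Let $u$ be a weak solution and $0<r\le1$. Then $\E\|u(t)\|^2$ is nonincreasing in $t$, and
\begin{equation}\label{eq:reg1}
 \E\int_0^\infty\Bigl(\Gamma_r(u,u)+\|g(u)\|_{\mu_r}^2\Bigr)\,dt\le Cr^2\|u_0\|^2 .
\end{equation}
For Kraichnan noise, moreover,
\begin{equation}\label{eq:reg2}
 \E\int_0^\infty\|g(u)\|_{\psi_r}^2\,dt\le Cr^{2-2\alpha}\|u_0\|^2 .
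\end{equation}
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:balance} with $\tilde u=0$ and $m=\psi_r$. By \eqref{eq:incr},
\[
 \E\|u(t)\|_{\phi_r}^2+\E\int_0^t\Bigl(\tfrac12\Gamma_r(u,u)+\|g(u)\|_{\mu_r}^2\Bigr)\,ds=\|u_0\|_{\phi_r}^2\le Cr^2\|u_0\|^2 .
\]
This proves \eqref{eq:reg1} and shows that $\E\|u(t)\|_{\phi_r}^2$ is nonincreasing. As $r\downarrow0$, the weight $r^{-2}\phi_r$ increases to the constant $\theta(0)/2$, which gives the first claim.

For Kraichnan noise, \eqref{eq:mu} gives $\mu_r\ge cr^{2\alpha}\psi_r$ on $\{|\zeta|\le2/r\}$. This bounds the part of \eqref{eq:reg2} that comes from these frequencies. The remaining frequencies are covered by the shells $1/r_j\le|\zeta|\le2/r_j$ with $r_j=2^{-j}r$, on which $\psi_{r_j}=1$. Since $\alpha<1$, their contributions $Cr_j^{2-2\alpha}\|u_0\|^2$ can be summed.
\end{proof}

\subsection{Existence of solutions}
For a convex $S\in C^2(\R)$ with bounded $S''$ and $S(0)=S'(0)=0$, put $g^S(a):=\int_0^aS'g'$ and $A^S(a):=\int_0^aS'A'$.

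\begin{theorem}[Well-posedness]\label{thm:wellposed}
Under Assumptions \ref{ass:noise} and \ref{ass:flux}, equation \eqref{eq:ito} has a unique weak solution $u$. It has the following properties.
\begin{enumerate}
\item[(i)] The solutions $u^\eps$ with $A$ replaced by $A_\eps(a):=A(a)+\eps a$ converge to $u$ strongly in $L^2(\Omega\times(0,T)\times D)$ as $\eps\downarrow0$, for every $T$.
\item[(ii)] For every $S$ as above, in the sense of distributions,
\[
 dS(u)+\sum_{\ell\in L}X_\ell g^S(u)\,dW^\ell\le\frac12\Delta A^S(u)\,dt .
\]
If $u_0$ is bounded, then $|u|\le\|u_0\|_\infty$ almost everywhere.
\item[(iii)] If $A'=(g')^2$ and $g'$ is Lipschitz, then any two solutions satisfy
\[
 \E\|(u-\tilde u)^+(t)\|_{L^1}\le\|(u_0-\tilde u_0)^+\|_{L^1}\quad\text{for almost every }t.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Uniqueness is part of Theorem \ref{thm:contraction}.

\emph{The viscous problem.} Take $V=L^2$ and $H=H^{-1}$, with weight $(1+|\zeta|^2)^{-1}$. Put $\mathcal Av=\frac12\Delta A_\eps(v)$ and $\mathcal B_\ell v=-X_\ell g(v)$. For $w=v-\tilde v$,
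\[
 2\langle\mathcal Av-\mathcal A\tilde v,w\rangle\le-(A(v)-A(\tilde v),w)-\eps\|w\|^2+C\|w\|\|w\|_{H^{-1}} .
\]
Since $\M1\le1$, Lemma \ref{lem:transfer} gives $\|\mathcal Bv-\mathcal B\tilde v\|^2_{\ell^2(H)}\le\|g(v)-g(\tilde v)\|^2$. As $\Gamma\ge0$, Theorem \ref{thm:KR} applies and provides a weak solution $u^\eps$.

Replacing $A$ by $A_\eps$ adds $\eps(a-b)^2$ to $\Gamma$. Theorem \ref{thm:reg} therefore gives $\E\|u^\eps(t)\|^2\le\|u_0\|^2$ and $\eps\,\E\int_0^\infty\|u^\eps\|_{\psi_r}^2\,dt\le Cr^2\|u_0\|^2$. Letting $r\downarrow0$ in the second bound, we find that $u^\eps\in L^2(\Omega\times(0,T);H^1)$.

\emph{The limit.} We use a device of Crandall and Pazy \cite{CP}. Let $(\cdot,\cdot)_T$ and $\|\cdot\|_T$ refer to $L^2(\Omega\times(0,T)\times D)$. For $\eps>\delta>0$, Lemma \ref{lem:balance} with $m=1$ gives $(\eps u^\eps-\delta u^\delta,u^\eps-u^\delta)_T\le0$. This inequality can be rewritten as
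\[
 (\eps+\delta)\|u^\eps-u^\delta\|_T^2\le(\eps-\delta)\bigl(\|u^\delta\|_T^2-\|u^\eps\|_T^2\bigr).
\]
Hence $\|u^\eps\|_T$ increases as $\eps\downarrow0$. It is bounded, so the same inequality shows that $u^\eps$ is a Cauchy family. Since $g$ and $A$ are Lipschitz, the limit is a weak solution. This proves existence and (i).

\emph{Entropy inequalities.} Because $u^\eps$ takes values in $H^1$, It\^o's formula for $S(u^\eps)$ is justified by mollification in $x$. Using $\Div\sigma_\ell=0$ and $\sum_\ell|\sigma_\ell\cdot p|^2=|p|^2$, we obtain
\[
 dS(u^\eps)+\sum_\ell X_\ell g^S(u^\eps)\,dW^\ell=\frac12\Delta A_\eps^S(u^\eps)\,dt-\frac12S''(u^\eps)\bigl(A_\eps'-(g')^2\bigr)(u^\eps)|\nabla u^\eps|^2\,dt .
\]
The last term is nonpositive. Integration over $D$ gives $\int S(u^\eps(t))\,dx\le\int S(u_0)\,dx$ almost surely. This yields the pathwise bound $\|u^\eps(t)\|\le\|u_0\|$. It also yields the maximum principle, if we choose $S$ to vanish exactly on $[-\|u_0\|_\infty,\|u_0\|_\infty]$. The pathwise bound and (i) allow us to pass to the limit in every term of the inequality, which proves (ii).

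\emph{Contraction in $L^1$.} Let $w=u^\eps-\tilde u^\eps$. Choose convex functions $S_\delta$ that increase to $a\mapsto a^+$ as $\delta\downarrow0$, with $0\le S_\delta''\le2\delta^{-1}1_{(0,\delta)}$. It\^o's formula gives
\[
 \frac d{dt}\E\int S_\delta(w)\,dx=\frac12\E\int S_\delta''(w)\Bigl(\bigl(g'(u^\eps)-g'(\tilde u^\eps)\bigr)^2\nabla u^\eps\cdot\nabla\tilde u^\eps-\eps|\nabla w|^2\Bigr)\,dx .
\]
The right-hand side is at most $C\delta\,\E[\|\nabla u^\eps\|\|\nabla\tilde u^\eps\|]$. Letting $\delta\downarrow0$ and then $\eps\downarrow0$ proves (iii).
\end{proof}

\begin{remark}\label{rem:burgers}
If $u_0$ is bounded, it suffices that $g$ and $A$ be locally Lipschitz. Indeed, one may make them constant outside a large interval, and (ii) then gives a unique bounded solution. For Burgers' flux $g(u)=u^2/2$ with $A'=(g')^2$, we have $\Gamma(a,b)=(a-b)^4/12$. In this case \eqref{eq:reg1} says that $u$ has half a derivative in $L^4$, however rough the noise is.
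\end{remark}

\begin{corollary}[Anomalous dissipation]\label{cor:diss}
Consider Kraichnan noise, and assume that $A'\ge c_0>0$ and $u_0\in L^2\cap\Hm$. Then $\E\|u(t)\|^2\to0$ as $t\to\infty$.
\end{corollary}

\begin{proof}
By \eqref{eq:mu}, we have $1\le C\mu+\psi_1$. Hence
\[
 c_0\|u\|^2\le\int_D\Gamma(u,0)\,dx+C\|g(u)\|_\mu^2+\|g(u)\|_{\psi_1}^2 .
\]
Theorem \ref{thm:contraction} with $\tilde u=0$ and \eqref{eq:reg2} show that $\E\|u(t)\|^2$ is integrable over $(0,\infty)$. It is also nonincreasing.
\end{proof}

\section{Discontinuous Galerkin approximations}\label{sec:dg}

\subsection{The DG formulation}
We write \eqref{eq:ito} as the first-order system
\[
 du=\frac12\Div p\,dt-\sum_{\ell\in L}q_\ell\,dW^\ell,\qquad p=\nabla A(u),\qquad q_\ell=\Div\bigl(\sigma_\ell g(u)\bigr).
\]
The variables $q_\ell$ are those of \cite{CK}. Neighboring elements are coupled through the recovery operator, which takes the place of numerical fluxes. Fix a noise cutoff $N$. We seek $u_h(t)$ and $q_{h,\ell}(t)$ in $\V$, with $u_h(0)=\Pi u_0$, such that for all $\varphi\in\V$
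\begin{equation}\label{eq:scheme}
\begin{split}
 d(u_h,\varphi)&=-\frac12(p_h,\nabla\Rec\varphi)\,dt-\sum_{\ell\in L_N}(q_{h,\ell},\varphi)\,dW^\ell,\\
 p_h&=\nabla\Rec\Pi A(u_h),\qquad(q_{h,\ell},\varphi)=-(\sigma_\ell g(u_h),\nabla\Rec\varphi).
\end{split}
\end{equation}
The It\^o correction is that of the full noise, even when the noise is truncated. In the DG case the mass matrix is block diagonal, and the auxiliary variables are eliminated locally.

\subsection{Well-posedness and stability of the schemes}
By \eqref{eq:rec}, the scheme is an SDE in the Hilbert space $\V$ with globally Lipschitz coefficients. It therefore has a unique solution with finite second moments. On the torus, $\V$ is finite-dimensional and the mean of $u_h$ is conserved.

Set $J:=\Rec\Pi$. Since $\Pi J=\Pi$, the function $Jf-f$ is orthogonal to $\V$ for every $f\in L^2$. Every $\chi\in\Y$ satisfies $\chi=J\chi$ and $(u_h,\chi)=(u_h,\Pi\chi)$. Therefore
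\begin{equation}\label{eq:schemeY}
 d(u_h,\chi)=-\frac12(\nabla JA(u_h),\nabla\chi)\,dt+\sum_{\ell\in L_N}(\sigma_\ell g(u_h),\nabla\chi)\,dW^\ell,\qquad\chi\in\Y .
\end{equation}

For $0<\lambda\le1$, let $a_\lambda(v,\chi):=\lambda(v,\chi)+(\nabla v,\nabla\chi)$. Let $\mathcal P_\lambda$ be the $a_\lambda$-orthogonal projection of $H^1$ onto $\Y$. Define $\mathcal K_\lambda f\in\Y$ by $a_\lambda(\mathcal K_\lambda f,\chi)=(f,\chi)$ for all $\chi\in\Y$, and set
\[
 \|f\|_{\lambda,h}^2:=(f,\mathcal K_\lambda f)=\sup_{\chi\in\Y\setminus\{0\}}\frac{(f,\chi)^2}{a_\lambda(\chi,\chi)} .
\]
As $\lambda\downarrow0$, these seminorms increase to a discrete $\Hm$ norm $\|f\|_{-1,h}$. The parameter $\lambda$ serves only to handle the low frequencies.

\begin{lemma}\label{lem:discrete}
Uniformly in $\lambda\in(0,1]$,
\begin{gather}
 \|f\|_{\lambda,h}^2\le\|f\|_{(\lambda+|\zeta|^2)^{-1}}^2\le\|f\|_{\lambda,h}^2+Ch^2\|f\|^2,\label{eq:d1}\\
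 \|v-\mathcal P_\lambda v\|\le Ch^{k+1}\|\nabla^{k+1}v\|,\label{eq:d2}\\
 \|f\|\le Ch^{-1}\|f\|_{\lambda,h}+C\|f-\Pi f\|.\label{eq:d3}
\end{gather}
\end{lemma}

\begin{proof}
Let $U=(\lambda-\Delta)^{-1}f$. Then $\|\nabla^2U\|\le\|f\|$ and $\mathcal K_\lambda f=\mathcal P_\lambda U$. The difference of the first two quantities in \eqref{eq:d1} equals $a_\lambda(U-\mathcal P_\lambda U,U-\mathcal P_\lambda U)$, which is at most $Ch^2\|f\|^2$ by \eqref{eq:approx}. The identity $(v-\mathcal P_\lambda v,f)=a_\lambda(v-\mathcal P_\lambda v,U-\mathcal P_\lambda U)$ and \eqref{eq:approx} then give \eqref{eq:d2}. Finally, by \eqref{eq:rec},
\[
 \|\Pi f\|^2=(f,Jf)-(f-\Pi f,Jf)\le C\bigl(h^{-1}\|f\|_{\lambda,h}+\|f-\Pi f\|\bigr)\|\Pi f\|,
\]
which implies \eqref{eq:d3}.
\end{proof}

\begin{lemma}\label{lem:ito}
Let $e$ be an $L^2$-valued It\^o process with square-integrable coefficients and deterministic $e(0)$. If $D$ is a torus, assume that $e$ has mean zero. Suppose that
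\[
 d(e,\chi)=-\frac12(\nabla Z,\nabla\chi)\,dt+\sum_\ell(\Sigma_\ell,\nabla\chi)\,dW^\ell,\qquad\chi\in\Y,
\]
with $Z\in L^2(\Omega\times(0,T);H^1)$. Then, as $\lambda\downarrow0$ and uniformly in $t\le T$,
\[
 \E\|e(t)\|_{\lambda,h}^2\le\|e(0)\|_{\lambda,h}^2+\E\int_0^t\Bigl(\sum_\ell\|\Div\Sigma_\ell\|_{\Hm}^2-(\mathcal P_\lambda Z,e)\Bigr)\,ds+o(1).
\]
\end{lemma}

\begin{proof}
Apply It\^o's formula to $(e,\mathcal K_\lambda e)$. Since $\Y\subset H^1$, the quadratic variation term of the $\ell$th mode is
\[
 \sup_{\chi\in\Y\setminus\{0\}}\frac{(\Sigma_\ell,\nabla\chi)^2}{a_\lambda(\chi,\chi)}\le\|\Div\Sigma_\ell\|_{\Hm}^2 .
\]
The drift term is $-(\nabla Z,\nabla\mathcal K_\lambda e)=-(\mathcal P_\lambda Z,e)+(Z,\lambda\mathcal K_\lambda e)$. By \eqref{eq:d1},
\[
 \|\lambda\mathcal K_\lambda e\|^2\le\lambda\|e\|_{\lambda,h}^2\le\|e\|^2_{\lambda/(\lambda+|\zeta|^2)} .
\]
Hence $\E\int_0^T|(Z,\lambda\mathcal K_\lambda e)|\,ds\to0$ by dominated convergence.
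\end{proof}

The schemes inherit the contraction property of the SPDE, for every polynomial degree.

\begin{theorem}[Discrete contraction]
Any two solutions of \eqref{eq:scheme} satisfy
\[
 \E\|u_h(t)-\tilde u_h(t)\|_{-1,h}^2\le\|u_h(0)-\tilde u_h(0)\|_{-1,h}^2 .
\]
\end{theorem}

\begin{proof}
We may assume that the right-hand side is finite. On the torus this forces equal means. Apply Lemma \ref{lem:ito} to $e=u_h-\tilde u_h$ with $Z=J(A(u_h)-A(\tilde u_h))\in\Y$. Since $e\in\V$, we have $(Z,e)=(A(u_h)-A(\tilde u_h),e)$. By Lemma \ref{lem:transfer}, the noise terms are at most $\|g(u_h)-g(\tilde u_h)\|^2$. Now use $\Gamma\ge0$ and let $\lambda\downarrow0$.
\end{proof}

\subsection{Error estimates}
From here on the noise is Kraichnan noise. We compare $u_h$ with $v:=\rho_r*u$, where
\begin{equation}\label{eq:r}
 r:=h^{\frac k{k+2}}\quad\text{in the DG case},\qquad r:=h\quad\text{in the spectral case}.
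\end{equation}
We write
\[
 e:=u_h-v,\qquad f:=g(u),\quad f_h:=g(u_h),\qquad z:=A(u),\quad z_h:=A(u_h).
\]
The process $v$ does not solve the SPDE, and its residual is not small. We compensate for this by adding $\|u\|_{(1-\hat\rho_r^2)/|\zeta|^2}^2$ to the squared error. The leading terms then combine as follows.

\begin{lemma}\label{lem:cancel}
With $m=1-\hat\rho_r^2$,
\begin{multline*}
 -(z_h-\rho_r*z,e)+\sum_{\ell\in L}\|X_\ell f_h-\rho_r*X_\ell f\|_{\Hm}^2-\langle z,u\rangle_m+\|f\|_{\M m}^2\\
 =-\Gamma_r(u_h,u)-\|f_h-f\|_\mu^2-2\langle f_h,f\rangle_{\mu_r}.
\end{multline*}
\end{lemma}

\begin{proof}
The first and third terms add up to
\begin{align*}
 &-(z_h,u_h)+(z_h,\rho_r*u)+(\rho_r*z,u_h)-(z,u)\\
 &\qquad=-\iint\rho_r(x-y)\bigl(u_h(x)-u(y)\bigr)\bigl(z_h(x)-z(y)\bigr)\,dx\,dy\\
 &\qquad=-\Gamma_r(u_h,u)-\|f_h\|^2-\|f\|^2+2\langle f_h,f\rangle_{\hat\rho_r}.
\end{align*}
By Lemma \ref{lem:transfer}, the other two terms add up to
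\[
 \|f_h\|_{\M1}^2+\|f\|_{\M1}^2-2\langle f_h,f\rangle_{\M\hat\rho_r}.
\]
It remains to use $1-\M1=\mu$ and $\hat\rho_r-\M\hat\rho_r=\mu-\mu_r$.
\end{proof}

\begin{theorem}[Error estimates]\label{thm:error}
Consider Kraichnan noise with $\alpha\in(0,1)$, and let Assumption \ref{ass:flux} hold. Let $u$ solve \eqref{eq:ito}, and let $u_h$ solve \eqref{eq:scheme} with $N\ge2/r$, where $r$ is given by \eqref{eq:r}. Fix $T>0$.
\begin{enumerate}
\item[(i)] Without further assumptions,
\begin{gather*}
 \sup_{t\le T}\E\|u_h(t)-u(t)\|_{\Hm}^2+\E\int_0^T\|g(u_h)-g(u)\|_{H^{-\alpha}}^2\,dt\le Cr^2\|u_0\|^2,\\
 \E\int_0^T\|\rho_r*g(u_h)-g(u)\|^2\,dt\le Cr^{2-2\alpha}\|u_0\|^2 .
\end{gather*}
\item[(ii)] Suppose that $|u_0|\le M$, and put $\gamma(s):=\inf\{\Gamma(a,b):|b|\le M,\ |a-b|\ge s\}$. Then, for all $s>0$,
\[
 \gamma(s)\,\E\bigl|\{(t,x)\in(0,T)\times D:|u_h-u|\ge2s\}\bigr|\le Cr^2\|u_0\|^2 .
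\]
If $g$ is not affine on any subinterval of $[-M-1,M+1]$, then $\gamma(s)>0$ for all $s>0$.
\item[(iii)] If $A'\ge c_0>0$, then
\[
 \E\int_0^T\|u_h-u\|^2\,dt\le Cr^2h^{-2\alpha}\|u_0\|^2 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Since $v$ has bounded spectrum, $e$ is an $L^2$-valued It\^o process. On the torus it has mean zero. By \eqref{eq:schemeY}, Lemma \ref{lem:ito} applies with
\[
 Z=Jz_h-\rho_r*z,\qquad\Sigma_\ell=1_{\{\ell\in L_N\}}\sigma_\ell f_h-\rho_r*(\sigma_\ell f).
\]

\emph{Consistency.} Because $Jz_h-z_h$ is orthogonal to $\V$,
\[
 -(\mathcal P_\lambda Z,e)=-(z_h-\rho_r*z,e)+\mathcal E,
\]
where
\[
 \mathcal E:=(Jz_h-z_h,v-\Pi v)-\bigl((I-\mathcal P_\lambda)(\rho_r*z),e\bigr).
\]
In the spectral case $v$ and $\rho_r*z$ belong to $\V$, so $\mathcal E=0$. In the DG case, we use \eqref{eq:approx}, \eqref{eq:d2}, and the bound $\|\nabla^{k+1}(\rho_r*\varphi)\|\le r^{-k-1}\|\varphi\|$ to get
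\[
 |\mathcal E|\le C(h/r)^{k+1}\|u\|\bigl(\|u\|+\|e\|\bigr).
\]
Now $(h/r)^{k+1}=hr$ by \eqref{eq:r}. Also $e-\Pi e=\Pi v-v$, so \eqref{eq:d3} gives
\begin{equation}\label{eq:einv}
 h\|e\|\le C\|e\|_{\lambda,h}+Ch\|u\|.
\end{equation}
Therefore
\begin{equation}\label{eq:cons}
 |\mathcal E|\le Cr^2\|u\|^2+Cr\|u\|\,\|e\|_{\lambda,h}.
\end{equation}

\emph{The omitted modes.} We have
\[
 \sum_{\ell\in L}\|\Div\Sigma_\ell\|_{\Hm}^2\le\sum_{\ell\in L}\|X_\ell f_h-\rho_r*X_\ell f\|_{\Hm}^2+\sum_{\ell\notin L_N}\|\rho_r*X_\ell f\|_{\Hm}^2 .
\]
If $|\eta|>N\ge2/r$ and $\hat\rho_r(\zeta+\eta)\ne0$, then $|\zeta|>1/r$, so that $\psi_r(\zeta)=1$. By Lemma \ref{lem:transfer}, the last sum is thus at most $2\nu(|\eta|>N)\|f\|_{\psi_r}^2\le Cr^{2\alpha}\|f\|_{\psi_r}^2$.

\emph{The main estimate.} Let $m=1-\hat\rho_r^2$. We add the inequality of Lemma \ref{lem:ito} to the identity of Lemma \ref{lem:balance} for $u$ and $\tilde u=0$, and apply Lemma \ref{lem:cancel}. Since $0\le\mu_r\le C\mu$,
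\[
 -2\langle f_h,f\rangle_{\mu_r}\le-2\langle f_h-f,f\rangle_{\mu_r}\le\tfrac12\|f_h-f\|_\mu^2+C\|f\|_{\mu_r}^2 .
\]
The two initial terms are at most $Cr^2\|u_0\|^2$. Indeed, $m/|\zeta|^2\le2\phi_r\le Cr^2$, and
\begin{equation}\label{eq:init}
 \|\varphi-\Pi\varphi\|_{\Hm}\le Ch\|\varphi\|,\qquad\|\varphi-\rho_r*\varphi\|_{\Hm}\le Cr\|\varphi\|,
\end{equation}
where the first bound is dual to \eqref{eq:approx} with $j=1$. Dropping the nonnegative term $\E\|u(t)\|^2_{m/|\zeta|^2}$ on the left, we arrive at
\begin{multline*}
 \E\|e(t)\|_{\lambda,h}^2+\E\int_0^t\Bigl(\Gamma_r(u_h,u)+\tfrac12\|f_h-f\|_\mu^2\Bigr)\,ds\\
 \le Cr^2\|u_0\|^2+\E\int_0^T\Bigl(C\|f\|_{\mu_r}^2+Cr^{2\alpha}\|f\|_{\psi_r}^2+|\mathcal E|\Bigr)\,ds+o(1).
\end{multline*}
Set $\Theta_\lambda:=\sup_{t\le T}\E\|e(t)\|_{\lambda,h}^2$, which is finite. By Theorem \ref{thm:reg} and \eqref{eq:cons}, the right-hand side is at most $Cr^2\|u_0\|^2+Cr\|u_0\|\Theta_\lambda^{1/2}+o(1)$. We absorb the middle term and let $\lambda\downarrow0$ with $h$ fixed. This gives
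\begin{equation}\label{eq:main}
 \limsup_{\lambda\downarrow0}\Theta_\lambda+\E\int_0^T\Bigl(\Gamma_r(u_h,u)+\|f_h-f\|_\mu^2\Bigr)\,dt\le Cr^2\|u_0\|^2 .
\end{equation}

\emph{Proof of} (i). By \eqref{eq:d1}, \eqref{eq:einv} and \eqref{eq:main}, we have $\E\|e(t)\|_{\Hm}^2\le Cr^2\|u_0\|^2$. Together with \eqref{eq:init} and \eqref{eq:mu}, this gives the first estimate. The second follows from \eqref{eq:main}, \eqref{eq:reg2} and
\[
 \|\rho_r*f_h-f\|^2\le Cr^{-2\alpha}\|f_h-f\|_\mu^2+2\|f\|_{\psi_r}^2 .
\]

\emph{Proof of} (ii). We have $|u|\le M$ by Theorem \ref{thm:wellposed}. Suppose that $|u_h(x)-u(x)|\ge2s$. Then, for almost every $y$, one of $u_h(x)$ and $u(x)$ lies at distance at least $s$ from $u(y)$. Hence
\[
 \gamma(s)\le\Gamma(u_h(x),u(y))+\Gamma(u(x),u(y)).
\]
Integrate against $\rho_r(x-y)$, and use \eqref{eq:main} and \eqref{eq:reg1}. The double integral in \eqref{eq:Gamma} is continuous in $(a,b)$, increases with the interval, and vanishes only if $g$ is affine on the interval. The positivity of $\gamma$ follows by compactness.

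\emph{Proof of} (iii). Now $c_0(a-b)^2\le\Gamma(a,b)+(g(a)-g(b))^2$. With \eqref{eq:incr} and Theorem \ref{thm:reg}, this gives
\begin{equation}\label{eq:ureg}
 \E\int_0^T\|u\|_{\psi_r}^2\,dt\le Cr^{2-2\alpha}\|u_0\|^2 .
\end{equation}
By \eqref{eq:phibounds} and \eqref{eq:incr}, the quantities $\|u-v\|$, $r\|\nabla v\|$ and $\|f\|_{\psi_r}$ are all bounded by $C\|u\|_{\psi_r}$. Jensen's inequality yields
\begin{equation}\label{eq:jensen}
 c_0\|e\|^2\le c_0\iint\rho_r(x-y)\bigl(u_h(x)-u(y)\bigr)^2dx\,dy\le\Gamma_r(u_h,u)+2\|f_h-f\|^2+C\|u\|_{\psi_r}^2 .
\end{equation}
Let $B\ge1$. We split the frequencies of $f_h-f$ at $|\zeta|=B/h\ge1/r$. Averaging $|e^{i\zeta\cdot\tau}-1|^2$ over $|\tau|\le h/B$ shows that
\[
 \int_{|\zeta|>B/h}|\hat f_h|^2\,d\zeta\le C\sup_{|\tau|\le h/B}\|u_h(\cdot+\tau)-u_h\|^2\le\frac CB\|e\|^2+Ch^2\|\nabla v\|^2 .
\]
In the last step we wrote $u_h=\Pi e+(\Pi v-v)+v$ and used \eqref{eq:shift} and \eqref{eq:approx}. Consequently,
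\[
 \|f_h-f\|^2\le C(B/h)^{2\alpha}\|f_h-f\|_\mu^2+\frac CB\|e\|^2+C\|u\|_{\psi_r}^2 .
\]
Insert this in \eqref{eq:jensen}, and fix $B$ so large that the term with $\|e\|^2$ is absorbed. Since $h\le r\le1$, the claim follows from \eqref{eq:main} and \eqref{eq:ureg}.
\end{proof}

\subsection{Some final remarks}
For Burgers' flux, truncated outside $[-M-1,M+1]$ as in Remark \ref{rem:burgers}, we have $\gamma(s)\ge s^4/12$ for $s\le1$. Part (ii) is then an error bound of order $r^{1/2}$ in weak $L^4$, for error levels up to $2$. It also gives convergence in measure for nonconvex fluxes such as that of Buckley and Leverett.

In the spectral case, the orders in Theorem \ref{thm:error} are $1$ in $\Hm$ and $1-\alpha$ in $L^2$. The first cannot be improved for $L^2$ data: a datum with spectrum in $1/h<|\zeta|\le2/h$ has $\Hm$ distance at least $h\|u_0\|/2$ from $\V$. The second cannot be improved even for $g(u)=A(u)=u$ on $\R^d$. Any higher order would imply $u\in L^2(\Omega\times(0,T);H^{1-\alpha})$, and by \cite[Thm.~1.3]{DGP} this fails for every $u_0\ne0$.

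The DG orders tend to these values as $k\to\infty$. We do not claim that they are sharp for fixed $k$. In particular, part (iii) yields convergence only for $k>2\alpha/(1-\alpha)$, whereas the filtered approximation in part (i) converges strongly for every $k\ge1$.

Corollary \ref{cor:diss} shows that numerical dissipation is necessary. Under its hypotheses and for $u_0\ne0$, no family of approximations that conserves the mean energy can converge to $u$ strongly in $L^2(\Omega\times(0,T)\times D)$ when $T$ is large. This applies to the unpenalized schemes of \cite{CK}. Whether their penalized schemes converge for Kraichnan noise remains open, because \eqref{eq:scheme} is a different method.

Finally, the contraction depends on the sign of $\mu$ and on the flux being the same for all modes. Our results therefore do not cover general heterogeneous rough fields, small tori, fluxes $g_\ell$ that depend on the mode, or an additional deterministic flux. Time discretization is not considered here.

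\appendix

\section{The Kraichnan noise on a large torus}\label{sec:app}

We complete the proof of Lemma \ref{lem:mu}. At $\zeta=0$ we have $\mu_r=w_r$, so fix $\zeta\ne0$ and set $R_0:=\max(|\zeta|,1/r)$. The measure $\nu$ is even, and $\frac d{d-1}\int|P_\eta\zeta|^2\,\nu(d\eta)=|\zeta|^2$. Hence, on $\R^d$ and on the torus alike, $\mu_r(\zeta)=\frac d{d-1}\int H\,d\nu$, where
\[
 H(\eta):=|P_\eta\zeta|^2\Bigl(\phi_r(\zeta)-\tfrac12\phi_r(\zeta+\eta)-\tfrac12\phi_r(\zeta-\eta)\Bigr)
\]
and $H(\pm\zeta):=0$. Let $\delta(\eta)$ be the distance from $\eta$ to $\{0,\zeta,-\zeta\}$. We claim that
\begin{equation}\label{eq:H}
 |H|+\delta\,|\nabla H|\le C\psi_r(\zeta)\min\bigl(1,|\eta|^2/R_0^2\bigr).
\end{equation}
To see this, note that
\[
 \bigl|\nabla_\eta|P_\eta\zeta|^2\bigr|\le\frac{2|P_\eta\zeta|\,|\zeta|}{|\eta|},\qquad\frac{|\zeta|^2}{R_0^2}\le\psi_r(\zeta).
\]
For $|\eta|\le R_0/2$, the claim follows from Taylor's formula, because $|\nabla^2\phi_r|\le CR_0^{-4}$ on the segment from $\zeta-\eta$ to $\zeta+\eta$. For $|\eta|>R_0/2$ there are two cases.
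\begin{itemize}
\item If $|\zeta|\ge1/r$, then $\psi_r(\zeta)=1$. Use $|P_\eta\zeta|\le|\zeta\pm\eta|$ and $|\nabla^j\phi_r(\zeta\pm\eta)|\le C|\zeta\pm\eta|^{-2-j}$.
\item If $|\zeta|<1/r$, use $|P_\eta\zeta|\le|\zeta|$ and $|\nabla^j\phi_r(\zeta\pm\eta)|\le Cr^2|\zeta\pm\eta|^{-j}$.
\end{itemize}

Put $G:=Hq$ and $n(\eta):=\psi_r(\zeta)\min(1,|\eta|^2/R_0^2)\,q(\eta)$. Since $|\nabla q|\le Cq/|\eta|$, the bound \eqref{eq:H} gives $|G|+\delta|\nabla G|\le Cn$. As $d\ge2$ and $0<\alpha<1$,
\[
 \sup n+\int_{\R^d}n\,d\eta\le Cw_r(\zeta).
\]
This proves the upper bound in \eqref{eq:mu} on $\R^d$. Splitting the integral at $\delta=1$, we also obtain $\int n/\delta\,d\eta\le Cw_r(\zeta)$.

Let $\kappa=2\pi/\Lambda\le1$, and tile $\R^d$ by cubes of side $\kappa$ centered at the points of $\widehat D$. The number of cubes within distance $2\sqrt d\,\kappa$ of $\{0,\pm\zeta\}$ is bounded by a constant depending only on $d$. On every other cube, $n/\delta$ varies by at most a constant factor. Therefore
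\[
 \Bigl|\kappa^d\sum_{\eta\in\widehat D\setminus\{0\}}G(\eta)-\int_{\R^d}G\,d\eta\Bigr|\le C\kappa^d\sup n+C\kappa\int_{\R^d}\frac n\delta\,d\eta\le C\kappa\,w_r(\zeta),
\]
with $C$ depending only on $d$ and $\alpha$. By the result on $\R^d$, the integral $\int G\,d\eta$ lies between $cw_r(\zeta)$ and $Cw_r(\zeta)$. If $\kappa$ is small enough, depending only on $d$ and $\alpha$, the same is true of the sum. The normalizing factor $\kappa^d\sum_{\eta\ne0}q(\eta)$ is bounded above and below for $\kappa\le1$. Hence \eqref{eq:mu} holds on the torus for all $\Lambda\ge\Lambda_0(d,\alpha)$. \qed

\end{document}
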